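# Extremal singularities for the Demailly–Pham inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all cases of equality in the Demailly–Pham lower bound for the log canonical threshold, both for arbitrary ideals and for plurisubharmonic functions. The extremal singularities are diagonal in suitable coordinates. For ideals this proves a conjecture of Bivià-Ausina in the local form stated by Baily. We also prove a linear stability estimate whose constant depends only on the dimension. For the F-pure threshold the diagonal classification is known to fail, and we prove that the extremal ideals are exactly those that become diagonal on a finite cover.

## 1. Introduction

Let $R$ be $\mathcal O_n=\mathbb C\{x_1,\dots,x_n\}$, or $k[[x_1,\dots,x_n]]$ with $k$ algebraically closed of any characteristic. Let $\mathfrak m$ be its maximal ideal. By *coordinates* we mean a regular system of parameters.

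Let $I$ be a proper ideal of height at least $l\ge1$. For $1\le j\le l$, let $e_j=e_j(I)$ be the multiplicity of the restriction of $I$ to a general $j$-dimensional linear subspace, and let $e_0=1$. Put
$$d_j=\frac{e_j}{e_{j-1}},\qquad E=\frac1{d_1}+\dots+\frac1{d_l}.$$
The Teissier–Rees–Sharp inequalities give $d_1\le\dots\le d_l$.

Demailly and Pham [DP] proved that the log canonical threshold satisfies $c(I)\ge E$ when $R=\mathcal O_n$ and $l=n$. They proved the same bound for plurisubharmonic (psh) functions. Rashkovskii [R] extended it to $l<n$, and Baily [B3] proved $\operatorname{fpt}(I)\ge E$ in characteristic $p$. The ideals $(x_1^{d_1},\dots,x_l^{d_l})$ give equality. The problem is to find all cases of equality.

### Previous results

- Equality in the weaker bound $c\ge n\,e_n^{-1/n}$ was classified by de Fernex, Ein and Mustață [dFEM2] for ideals, and by Rashkovskii [R] for psh functions.
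- The case $l=1$ was settled by Guan and Zhou [GZ] for psh functions, and by Baily [B2] for the F-pure threshold.
- Rashkovskii [R] treated torus-invariant psh functions. Bivià-Ausina [BA] treated ideals having the same threshold as the smallest monomial ideal containing them.
- Ideals generated by forms of one degree were treated in [dFEM1] in characteristic zero, and by Baily [B1] in characteristic $p$.
- Baily [B3] then treated all homogeneous ideals, proving the graded case of a conjecture of Bivià-Ausina. He conjectured that in characteristic zero every extremal ideal is diagonal in analytic coordinates, up to integral closure, and verified this for $n=2$. He also showed that this statement is false for the F-pure threshold.

### New results

For coordinates $y$ and $w\in\mathbb R_{\ge0}^n$, let $v_{y,w}$ be the monomial valuation with $v_{y,w}(y_i)=w_i$. Write $|w|=\sum w_i$ and define
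$$c_{\rm mon}(I)=\inf\{|w| : v_{y,w}(I)\ge1\text{ for some coordinates }y\}.$$
This is the best upper bound for $c(I)$ obtainable from a Newton polyhedron. In characteristic $p$, $c(I)$ is defined by divisorial valuations (§3). Set
$$\kappa=1+(n-1)(l+1)\le n^2 .$$

**Theorem A.** *In every characteristic:*

1. $E\le c(I)\le c_{\rm mon}(I)\le E+\kappa\,(c(I)-E)$.
2. *$c(I)=E$ if and only if the $d_j$ are integers and $\overline I=\overline{(y_1^{d_1},\dots,y_l^{d_l})}$ for some coordinates $y$.*

Now let $\varphi$ be psh near $0\in\mathbb C^n$, and assume that $c(\varphi)=\sup\{t:e^{-2t\varphi}\in L^1\text{ near }0\}$ is finite. Let $L$ be an $l$-dimensional linear subspace such that $\varphi|_L$ lies in the domain of definition $\widetilde{\mathcal E}$ of the Monge–Ampère operator. This holds, for example, if $\varphi|_L$ is locally bounded off $0$. Let $e_j$ be the Lelong number of $(dd^c\varphi|_L)^j$ at $0$, and define $d_j$ and $E$ as before. Again $d_1\le\dots\le d_l$ [DP, Lemma 2.1].

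The case $l=n$ is the setting of [DP]. Taking $L$ general gives the setting of [R]. Write
$$\psi_{y,w}=\max_{w_i>0}\frac{\log|y_i|}{w_i},\qquad c_{\rm mon}(\varphi)=\inf\{|w|:\varphi\le\psi_{y,w}+O(1)\text{ for some }y\}.$$

**Theorem B.**

1. $E\le c(\varphi)\le c_{\rm mon}(\varphi)\le E+\kappa\,(c(\varphi)-E)$.
2. *$c(\varphi)=E$ if and only if, in some holomorphic coordinates,*
$$\varphi\le\psi+O(1),\qquad\text{where }\ \psi=\max_{i\le l}d_i\log|y_i| .$$
*In that case the coordinates can be chosen so that also the multiplier ideals $\mathcal J(t\varphi)$ and $\mathcal J(t\psi)$ agree at $0$ for all $t>0$.*

In characteristic $p$, the letter $q$ denotes a power of $p$, and $\operatorname{fpt}(I)=\sup\{m/q: I^m\not\subset\mathfrak m^{[q]}\}$.

**Theorem C.** *Let $\operatorname{char}k=p>0$. Then $\operatorname{fpt}(I)=E$ if and only if there are a module-finite extension domain $S\supset R$ and elements $y_1,\dots,y_n\in S$, with rational powers $y_i^{d_i}\in S$ for $i\le l$, such that*
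$$(y_1,\dots,y_n)=\mathfrak mS\qquad\text{and}\qquad\overline{IS}=\overline{(y_1^{d_1},\dots,y_l^{d_l})}.$$

The extension cannot be omitted, and here the $d_j$ need not be integers (§6.5). We do not claim that $\kappa$ is optimal. It must grow with $n$: for $l=1$, a nondegenerate complex quadric in $n\geq2$ variables has $E=1/2$, $c=1$ and $c_{\rm mon}=n/2$.

### Method

As in [dFEM2, DP, B1, B3], we study the initial ideals of the powers of $I$. The new ingredient is a refinement of the Demailly–Pham inequality that produces coordinates. There are coordinates $y$ such that every divisorial valuation $v$, with log discrepancy $A(v)$, satisfies
$$l\,A(v)+v(y_1)+\dots+v(y_l)\ \ge\ (l+1)\,E\,v(I).$$
We always have $\sum v(y_i)\le A(v)$. So if $A(v)$ is close to $E\,v(I)$, then $A(v)-\sum v(y_i)$ is small, and this forces $v$ to be nearly monomial.

We use standard facts on multiplicities and integral closure from [HS]. Among them is Rees's theorem: in a formally equidimensional local ring, ideals $\mathfrak a\subset\overline{\mathfrak b}$ of finite colength and equal multiplicity have the same integral closure.

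## 2. A convexity inequality

Fix real numbers $\lambda_1\ge\dots\ge\lambda_l>0$. Put $\lambda_j=0$ for $j>l$, and $E=\sum\lambda_j$. In the theorems, $\lambda_j=1/d_j$. Write $\mathbf e_i$ for the unit vectors and $\mathbf 1=(1,\dots,1)$. We identify $\mathbb R^j$ with the span of $\mathbf e_1,\dots,\mathbf e_j$.

**Lemma 2.1.** *Let $w\in\mathbb R^l_{\ge0}$ satisfy $w_1\cdots w_j\ge\lambda_1\cdots\lambda_j$ for all $j\le l$. With $\chi(t)=t-1-\log t$,*
$$|w|-E\ge\sum_{i\le l}\lambda_i\,\chi(w_i/\lambda_i).$$
*In particular $|w|\ge E$, and $|w|\to E$ forces $w\to\lambda$.*

*Proof.* The difference of the two sides is
$$\sum_i\lambda_i\log\frac{w_i}{\lambda_i}=\sum_j(\lambda_j-\lambda_{j+1})\log\frac{w_1\cdots w_j}{\lambda_1\cdots\lambda_j}\ge0.\qquad\square$$

Call $g:\mathbb R^l_{\ge0}\to\mathbb R_{\ge0}$ *admissible* if it is superadditive, homogeneous of degree one, and
$$\int_{\mathbb R^j_{\ge0}}e^{-g}\le\frac1{\lambda_1\cdots\lambda_j}\qquad(1\le j\le l).$$
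Such a function is concave and nondecreasing.

**Lemma 2.2.**

1. *If $g$ is admissible, then $g(\mathbf 1)\ge E$ and $\sum_{i\le l}g(\mathbf 1+\mathbf e_i)\ge(l+1)E$.*
2. *If the $g_m$ are admissible and $g_m(\mathbf 1)\to E$, then $g_m(\beta)\to\langle\lambda,\beta\rangle$ for every $\beta\in\mathbb R^l_{>0}$.*

*Proof.* (1) Let $\xi=(\xi_1,\dots,\xi_l)$ consist of independent exponential random variables of mean $1$. The vector $X_j=(\xi_1/\lambda_1,\dots,\xi_j/\lambda_j)$ has density $\lambda_1\cdots\lambda_j\,e^{-\langle\lambda,\cdot\rangle}$ on $\mathbb R^j_{\ge0}$. Admissibility therefore says
$$\mathbb E\exp\big(\langle\lambda,X_j\rangle-g(X_j)\big)\le1 .$$
Jensen's inequality gives $\mathbb Eg(X_j)\ge\mathbb E\langle\lambda,X_j\rangle=j$. Since $\xi=\sum_j(\lambda_j-\lambda_{j+1})X_j$, concavity and superadditivity give
$$g(\mathbf 1)\ge\mathbb Eg(\xi)\ge\sum_jj(\lambda_j-\lambda_{j+1})=E.\tag{2.1}$$

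Next, $\mathbb E\xi_i=1$ and $\mathbb E[\xi_i\xi]=\mathbf 1+\mathbf e_i$. Jensen's inequality for the probability measure weighted by $\xi_i$ gives $g(\mathbf 1+\mathbf e_i)\ge\mathbb E[\xi_ig(\xi)]$. By homogeneity,
$$\int g(\beta)e^{-s|\beta|}d\beta=s^{-l-1}\,\mathbb Eg(\xi).$$
Differentiating at $s=1$ gives $\sum_i\mathbb E[\xi_ig(\xi)]=(l+1)\mathbb Eg(\xi)$. Together with (2.1), this proves (1).

(2) Let $\omega_m$ be a supergradient of $g_m$ at $\mathbf 1$. By homogeneity, $g_m\le\langle\omega_m,\cdot\rangle$ and $|\omega_m|=g_m(\mathbf 1)$. Integrating $e^{-\langle\omega_m,\cdot\rangle}\le e^{-g_m}$ over each $\mathbb R^j_{\ge0}$ shows that Lemma 2.1 applies to $\omega_m$. Hence $\omega_m\to\lambda$.

The function $\langle\omega_m,\cdot\rangle-g_m$ is nonnegative and convex. By (2.1), its expectation at $\xi$ tends to $0$. Its value at $\beta$ is at most its mean over a small ball centered at $\beta$, so this value also tends to $0$. $\square$

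## 3. Construction of the coordinates

### 3.1. Thresholds

A *divisorial valuation* is a positive multiple of $\operatorname{ord}_Z$, where $Z$ is a prime divisor on a normal birational model of $\operatorname{Spec}R$. For $h\in R$ put
$$c^h(I)=\inf_v\frac{A(v)+v(h)}{v(I)},\qquad c(I)=c^1(I),$$
where $v$ ranges over divisorial valuations with $v(I)>0$. Monomial valuations with rational weights show that $c(I)\le c_{\rm mon}(I)$. For $R=\mathcal O_n$, the number $c^h(I)$ is the supremum of the $t$ for which $|h|^2|I|^{-2t}$ is integrable near $0$. Here $|I|$ is the norm of a tuple of generators.

For $v=\operatorname{ord}_Z$, the number $A(v)+v(h)$ is the order along $Z$ of $h\,dy_1\wedge\dots\wedge dy_n$, viewed as a logarithmic form. This gives two standard inequalities.

In characteristic zero, a wedge of logarithmic differentials is a logarithmic form. Hence
$$A(v)+v(\partial f/\partial y_i)\ge v(f)+\sum_{j\ne i}v(y_j).\tag{3.1}$$

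In characteristic $p$, write $f=\sum_{r\in[0,q)^n}y^rf_r^q$ and put $\operatorname{Tr}f=f_{(q-1)\mathbf 1}$. This is the iterated Cartier operator on top forms. It preserves logarithmic forms, and $\operatorname{Tr}(h^qf)=h\operatorname{Tr}f$. Hence
$$q\big(A(v)+v(\operatorname{Tr}f)\big)\ge A(v)+v(f).\tag{3.2}$$

Either inequality implies $A(v)\ge\sum_iv(y_i)$. In particular $c^{y_i}(I)\le2c(I)$.

### 3.2. Initial exponents

Order $\mathbb N^n$ lexicographically, comparing the last entry first. For $f\neq0$, let $\operatorname{in}(f)$ be the least exponent occurring in $f$, in the coordinates $x$. Then $\operatorname{in}(ff')=\operatorname{in}(f)+\operatorname{in}(f')$. If $\mathfrak b$ has finite colength, Gaussian elimination modulo a power of $\mathfrak m$ shows that this colength is $\#(\mathbb N^n\setminus\operatorname{in}(\mathfrak b))$.

Put $L_j=\{x_{j+1}=\dots=x_n=0\}$ and $L=L_l$. We have $\operatorname{in}(f)\in\mathbb N^j$ exactly when $f|_{L_j}\ne0$, and then $\operatorname{in}(f)=\operatorname{in}(f|_{L_j})$.

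We work under the following hypothesis on a proper ideal $I$.

> **(H)** For $1\le j\le l$, the ideal $I|_{L_j}$ has finite colength and multiplicity at most $(\lambda_1\cdots\lambda_j)^{-1}$.

In Theorems A and C, (H) holds with $\lambda_j=1/d_j$ after a general linear change of coordinates.

Let $\Gamma_m=\operatorname{in}(I^m)\cap\mathbb N^l$. For $\beta\in\mathbb R_{\ge0}^l$ define
$$g_I(\beta)=\sup\{tm:\ t\ge0,\ m\ge1,\ \gamma\in\Gamma_m,\ t\gamma\le\beta\text{ componentwise}\}.$$
Since $I^m\subset\mathfrak m^m$, we have $g_I(\beta)\le|\beta|$. The function $g_I$ is homogeneous. It is superadditive because we may restrict to rational $t$, and $\Gamma_m+\Gamma_{m'}\subset\Gamma_{m+m'}$.

If $g_I(\beta)<1$, then $\lfloor m\beta\rfloor\notin\Gamma_m$. So the volume of $\{g_I<1\}\cap\mathbb R^j_{\ge0}$ is at most $m^{-j}$ times the colength of $I^m|_{L_j}$. Letting $m\to\infty$ gives
$$\int_{\mathbb R^j_{\ge0}}e^{-g_I}=j!\operatorname{vol}\big(\{g_I<1\}\cap\mathbb R^j_{\ge0}\big)\le e(I|_{L_j}).\tag{3.3}$$
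Thus (H) implies that $g_I$ is admissible.

**Lemma 3.1.** *Let $\operatorname{in}(f)=\gamma$ and $t\ge0$. There is $h\in R$ with $\operatorname{in}(h)=\lfloor t\gamma\rfloor$ and $A(v)+v(h)\ge t\,v(f)$ for all divisorial $v$.*

*Proof.* In characteristic $p$, choose $b/q\ge t$ with $\lfloor b\gamma/q\rfloor=\lfloor t\gamma\rfloor$. Write $b\gamma=q\lfloor t\gamma\rfloor+r$. Then
$$h=(f^b)_r=\operatorname{Tr}\big(x^{(q-1)\mathbf 1-r}f^b\big)$$
has the required initial exponent, and (3.2) gives the inequality.

In characteristic zero we find such an $h$ in the multiplier ideal $\mathcal J(f^t)$, by induction on $n$. The case $n=0$ is trivial. We use the restriction theorem: $\mathcal J((f|_H)^t)\subset\mathcal J(f^t)|_H$ for a smooth hypersurface $H$ with $f|_H\neq0$. See [L, §9.5], and [JM, Appendix A] for excellent regular rings.

Write $f=x_n^{\gamma_n}f'$ and $H=\{x_n=0\}$. By induction there is $h'\in\mathcal J((f'|_H)^t)$ with initial exponent $(\lfloor t\gamma_i\rfloor)_{i<n}$. Pass to the cover $x_n=s^N$. By the restriction theorem, $h'$ extends to an element $h''$ of the multiplier ideal of $(f')^t$ on the cover. After averaging over the $N$-th roots of unity, we may assume $h''\in R$. The ramification formula then gives
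$$A(v)-(1-1/N)\,v(x_n)+v(h'')>t\,v(f')$$
for all divisorial $v$. Choose $N$ with $1-1/N\ge t\gamma_n-\lfloor t\gamma_n\rfloor$, and take $h=x_n^{\lfloor t\gamma_n\rfloor}h''$. $\square$

**Corollary 3.2.** *If $\alpha\in\mathbb N^l$ and $s<g_I(\alpha+\mathbf 1)$, there is $h$ with $\operatorname{in}(h)=\alpha$ and $c^h(I)>s$.*

*Proof.* Choose $f\in I^m$ with $\gamma=\operatorname{in}(f)\in\Gamma_m$, and $t$ with $tm>s$ and $t\gamma\le\alpha+\mathbf 1$. After decreasing $t$ slightly, $\lfloor t\gamma\rfloor\le\alpha$. Multiply the element given by Lemma 3.1 by a suitable monomial. $\square$

Call coordinates $y$ *adapted* if $y_j=x_j$ for $j>l$.

**Proposition 3.3.** *Under (H) we have $c(I)\ge E$, and there are adapted coordinates $y$ with*
$$\sum_{i\le l}c^{y_i}(I)\ge(l+1)E.$$

*Proof.* The first claim follows from Corollary 3.2 with $\alpha=0$ and Lemma 2.2.

Put $\mu_i=g_I(\mathbf 1+\mathbf e_i)$ and consider the ideals $\mathfrak b_s=\{h:c^h(I)\ge s\}$. For $s<\mu_i$, Corollary 3.2 gives an element of $\mathfrak b_s\cap\mathfrak m$ whose linear part lies in $x_i+\operatorname{span}(x_{i+1},\dots,x_n)$.

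For $s$ close enough to $\mu_i$ we have $\mathfrak b_s\subset\mathfrak b_{\mu_i}+\mathfrak m^2$. For complete $R$ this is Chevalley's lemma, since $\bigcap_{s<\mu_i}\mathfrak b_s=\mathfrak b_{\mu_i}$. For $\mathcal O_n$, a log resolution shows that in fact $\mathfrak b_s=\mathfrak b_{\mu_i}$.

So there is $y_i\in\mathfrak b_{\mu_i}\cap\mathfrak m$ with a linear part of the same form. Then $y_1,\dots,y_l,x_{l+1},\dots,x_n$ are coordinates, and $\sum\mu_i\ge(l+1)E$ by Lemma 2.2. $\square$

## 4. Proof of Theorem A

For coordinates $y$, define
$$u_i=\begin{cases}c^{y_i}(I)-c(I)&i\le l,\\0&i>l,\end{cases}\qquad a=c(I)-|u|,\qquad w(I,y)=u+a\mathbf 1\in\mathbb R^n.\tag{4.1}$$
Note that $u_i\ge0$ and $|w(I,y)|=c(I)+(n-1)a$.

**Lemma 4.1.** *We have $a\ge0$ and $v_{y,w(I,y)}(I)\ge1$.*

*Proof.* We first show that every divisorial $v$ satisfies
$$v\le v_{y,\omega}\ \text{ on }R,\qquad\text{where }\ \omega_i=A(v)-\sum_{j\ne i}v(y_j).\tag{4.2}$$
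It suffices to prove $v(f)\le\langle\omega,\alpha\rangle$ for each vertex $\alpha$ of the Newton polyhedron of a nonzero $f\in\mathfrak m$.

In characteristic zero, (3.1) says that $\partial/\partial y_i$ lowers $v$ by at most $\omega_i$. Since $\partial^\alpha f$ is a unit, the claim follows.

In characteristic $p$, put $b=\lfloor(q-1)/|\alpha|\rfloor$. Since $\alpha$ is a vertex, $y^{b\alpha}$ occurs in $f^b$. So $\operatorname{Tr}(y^{(q-1)\mathbf 1-b\alpha}f^b)$ is a unit, and (3.2) gives
$$b\,\big(v(f)-v(y^\alpha)\big)\le(q-1)\Big(A(v)-\sum_jv(y_j)\Big).$$
Divide by $b$ and let $q\to\infty$. This proves (4.2).

Now choose $v$ with $v(I)=1$ and $A(v)\le c(I)+\varepsilon$. By the definition of $c^{y_j}$, we have $v(y_j)\ge u_j-\varepsilon$ for all $j$. Hence $a\ge-(n+1)\varepsilon$ and $\omega\le w(I,y)+n\varepsilon\mathbf 1$. Apply (4.2) and let $\varepsilon\to0$. $\square$

**Lemma 4.2.** *Assume (H). If $y$ is adapted and $v_{y,w}(I)\ge1$, then the product of the $j$ largest of $w_1,\dots,w_l$ is at least $\lambda_1\cdots\lambda_j$.*

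*Proof.* Reorder so that $w_1\ge\dots\ge w_l$. Since $I|_L$ has finite colength, $w_l>0$. Put $b_i=\lfloor m/w_i\rfloor$ for large $m$. Then $I^m|_L\subset\overline{(y_1^{b_1},\dots,y_l^{b_l})}$. The latter ideal has multiplicity $b_1\cdots b_j$ on a general smooth $j$-dimensional subspace of $L$, and hence at least this multiplicity on $L_j$. So $m^j/(\lambda_1\cdots\lambda_j)\ge b_1\cdots b_j$. Let $m\to\infty$. $\square$

We will twice use the following observation, for adapted $y$.

> **(N)** If $\mathfrak a$ is generated by monomials in $y_1,\dots,y_l$, and $\mathfrak b\subset\mathfrak a$ satisfies $\mathfrak b|_L=\mathfrak a|_L$, then $\mathfrak b=\mathfrak a$.

Indeed, $\mathfrak a\cap(y_{l+1},\dots,y_n)=(y_{l+1},\dots,y_n)\mathfrak a$, so Nakayama's lemma applies.

*Proof of Theorem A.* Take $y$ from Proposition 3.3 and put $w=w(I,y)$. Then
$$a=(l+1)c(I)-\sum_{i\le l}c^{y_i}(I)\le(l+1)(c(I)-E).$$
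Hence $|w|\le E+\kappa(c(I)-E)$. With Lemma 4.1, this proves (1).

Suppose $c(I)=E$. Then $|w|=E$. By Lemmas 4.2 and 2.1, $w=\lambda$ after permuting $y_1,\dots,y_l$. Thus $I$ is contained in the ideal $\mathfrak a$ generated by the $y^\alpha$ with $\alpha\in\mathbb N^l$ and $\langle\lambda,\alpha\rangle\ge1$.

The multiplicity of $\mathfrak a|_L$ is $l!$ times the volume of the complement of its Newton polyhedron. Therefore
$$d_1\cdots d_l=e(I|_L)\ge e(\mathfrak a|_L)\ge d_1\cdots d_l .$$
So this polyhedron is all of $\{\alpha\geq0:\langle\lambda,\alpha\rangle\ge1\}$. Its vertices $d_i\mathbf e_i$ are then integral, and $\mathfrak a=\overline{(y_1^{d_1},\dots,y_l^{d_l})}$. By Rees's theorem, $(I\mathfrak a^r)|_L=\mathfrak a^{r+1}|_L$ for some $r$. By (N), $I\mathfrak a^r=\mathfrak a^{r+1}$, so $\overline I=\mathfrak a$.

Conversely, if $\overline I$ has this form, then $v_{y,\lambda}(I)=1$, and so $c(I)\le E$. $\square$

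There is also a valuative form of the result. In characteristic zero, let $v$ be a real valuation centered at $\mathfrak m$ with $A(v)<\infty$, in the sense of [JM]. Put $\mathfrak a_m=\{f:v(f)\ge m\}$, $e_j(v)=\lim e_j(\mathfrak a_m)/m^j$, and $E(v)=\sum_{j\le n}e_{j-1}(v)/e_j(v)$. The limits exist by the Minkowski inequality and are positive by Izumi's inequality.

**Corollary 4.3.** *There are coordinates $y$ with*
$$0\le A(v)-\sum_iv(y_i)\le(n+1)\big(A(v)-E(v)\big).$$
*In particular, $A(v)=E(v)$ if and only if $v$ is monomial in some coordinates.*

*Proof.* By [JM, §§5–6], $m\,c^h(\mathfrak a_m)\le A(v)+v(h)$. Also $A(v)\ge\sum v(y_i)$, with equality exactly when $v$ is monomial in $y$. Apply Proposition 3.3 to $\mathfrak a_m$ with $l=n$. This gives coordinates, depending on $m$, with $nA(v)+\sum v(y_i)\ge(n+1)E(v)-o(1)$. Since each $\mathfrak a_m$ has finite colength, $v$ takes only finitely many values $\le A(v)$ on $R$. So the error term can be dropped for large $m$. Finally, a monomial valuation with weights $w_1\ge\dots\ge w_n$ has $e_j=(w_1\cdots w_j)^{-1}$, and hence $A(v)=E(v)$. $\square$

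## 5. Proof of Theorem B

Let $c^h(\varphi)$ be the supremum of the $t$ for which $|h|^2e^{-2t\varphi}$ is integrable near $0$. Integration in polar coordinates gives $c^h(\psi_{y,w})=|w|+v_{y,w}(h)$. In particular $c(\varphi)\le c_{\rm mon}(\varphi)$.

### 5.1. Approximation

Put $J_m=\mathcal J(m\varphi)\subset\mathcal O_n$. This ideal is proper for large $m$. Demailly's approximation theorem [D] gives
$$m\varphi\le\log|J_m|+O(1).\tag{5.1}$$
For every $h\ne0$ we then have
$$\frac1{m\,c^h(J_m)}\le\frac1{c^h(\varphi)}\le\frac1{m\,c^h(J_m)}+\frac1m.\tag{5.2}$$
The first inequality follows from (5.1). The second follows from Hölder's inequality: for $0<t<m$,
$$\int|h|^2e^{-2t\varphi}\le\Big(\int|h|^2|J_m|^2e^{-2m\varphi}\Big)^{t/m}\Big(\int|h|^2|J_m|^{-2t/(m-t)}\Big)^{1-t/m}.$$

By (5.1) and the comparison theorem for Lelong numbers, $J_m|_L$ has finite colength and $e_j(J_m|_L)\le m^je_j$; see [DP, proof of Lemma 3.1 and §3.5]. So $J_m$ satisfies (H) with weights $\lambda/m$, for a general flag in $L$. Proposition 3.3 and (5.2) give $c(\varphi)\ge E$.

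The next lemma is Kiselman's convexity argument [K].

**Lemma 5.1.** *Fix coordinates $y$. If $v_{y,w^{(r)}}(J_r)\ge r$ for all large $r$, and $w^{(r)}\to w\ne0$, then $\varphi\le\psi_{y,w}+O(1)$.*

*Proof.* For small $\rho>0$, the function
$$\Phi(\tau)=\sup\{\varphi:|y_i|\le\rho e^{-\tau_i}\text{ for all }i\}$$
is convex on $\mathbb R^n_{\ge0}$. For $\tau\in\mathbb R^n_{>0}$, convexity and (5.1) give
$$\Phi(\tau)-\Phi(0)\le\lim_{t\to\infty}\frac{\Phi(t\tau)}t\le-\frac{v_{y,\tau}(J_r)}r\le-\min_i\frac{\tau_i}{w^{(r)}_i}.$$
Letting $r\to\infty$ gives $\Phi(\tau)\le\Phi(0)-\min_{w_i>0}\tau_i/w_i$, which is the assertion. $\square$

### 5.2. Stability

Fix adapted coordinates $y$, and define $a$ and $w(\varphi,y)$ by (4.1) with $\varphi$ in place of $I$. By (5.2), $w(\varphi,y)=\lim_r r\,w(J_r,y)$. Lemmas 4.1 and 5.1 therefore give
$$a\ge0,\qquad\varphi\le\psi_{y,w(\varphi,y)}+O(1).\tag{5.3}$$
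The conclusion of Lemma 4.2 also passes to the limit, so it holds for $w(\varphi,y)$.

Let $y^{(m)}$ be the coordinates that Proposition 3.3 gives for $J_m$. The numbers $m\,c^{y_i^{(m)}}(J_m)\le2m\,c(J_m)$ are bounded. So (5.2) gives
$$\sum_{i\le l}c^{y_i^{(m)}}(\varphi)\ge(l+1)E-O(1/m).$$
Put $w^{(m)}=w(\varphi,y^{(m)})$, and let $a_m$ be the corresponding value of $a$. Then
$$0\le a_m\le(l+1)(c(\varphi)-E)+O(1/m),\qquad|w^{(m)}|=c(\varphi)+(n-1)a_m .$$
With (5.3), this proves part (1).

### 5.3. Equality

If $\varphi\le\psi+O(1)$, then $c(\varphi)\le c(\psi)=E$, so equality holds.

Conversely, assume $c(\varphi)=E$. Then $a_m\to0$ and $|w^{(m)}|\to E$. Permute the first $l$ coordinates of each $y^{(m)}$ so that their weights decrease. Lemma 2.1 and (4.1) give
$$w^{(m)}\to\lambda,\qquad c^{y_i^{(m)}}(\varphi)\to E+\lambda_i\quad(i\le l).$$
We show that a single one of these coordinate systems suffices.

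Write $\mathfrak a_s(y)=\{h:v_{y,\lambda}(h)\ge s\}$. By (5.3),
$$v_{y^{(m)},w^{(m)}}(h)\ge c^h(\varphi)-|w^{(m)}|.$$
There are only finitely many exponents of degree less than $N$. So for fixed $h,s,N$,
$$c^h(\varphi)>E+s\ \Longrightarrow\ h\in\mathfrak a_s(y^{(m)})+\mathfrak m^N\quad\text{for }m\gg0.\tag{5.4}$$

The semigroup generated by the $\lambda_j$ is discrete. So there is $\delta>0$ with $\mathfrak a_{\lambda_i-\delta}=\mathfrak a_{\lambda_i}$ for all $i\le l$, in any coordinates. Fix $y=y^{(m_0)}$ with $c^{y_i}(\varphi)>E+\lambda_i-\delta$ for all $i\le l$.

Given $N$, (5.4) shows that $y_i\in\mathfrak a_{\lambda_i}(y^{(m)})+\mathfrak m^N$ for $m\gg0$. Hence, for all $s$,
$$\mathfrak a_s(y)+\mathfrak m^N\subset\mathfrak a_s(y^{(m)})+\mathfrak m^N .$$
The two sides have the same colength, so they are equal. Now (5.4) and Krull's intersection theorem give $v_{y,\lambda}(h)\ge c^h(\varphi)-E$ for every $h$. In particular $v_{y,\lambda}(J_r)\ge r-E$. Lemma 5.1, with the weights $r\lambda/(r-E)$, yields $\varphi\le\psi+O(1)$ for $\psi=\psi_{y,\lambda}$.

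It remains to compare multiplier ideals. We have $\mathcal J(t\varphi)\subset\mathcal J(t\psi)$. The larger ideal is generated by finitely many monomials $y^\alpha$ with $\alpha\in\mathbb N^l$ and $\langle\lambda,\alpha+\mathbf 1\rangle>t$.

The functions $g_m=m\,g_{J_m}$ are admissible for $\lambda$. By Corollary 3.2, $g_m(\mathbf 1)\le m\,c(J_m)\to E$. Take one sufficiently large $m$. By Lemma 2.2(2), Corollary 3.2 and (5.2), each of these finitely many $\alpha$ is the initial exponent of an element of $\mathcal J(t\varphi)$, for the flag chosen for $J_m$. So the colength of $\mathcal J(t\varphi)|_L$ is at most that of $\mathcal J(t\psi)|_L$. The two restrictions are therefore equal, and (N) finishes the proof. $\square$

## 6. Proof of Theorem C

Let $R=k[[x]]$ have characteristic $p$. Choose general linear coordinates, so that (H) holds with $\lambda_j=1/d_j$. Write $(x_{>i})=(x_{i+1},\dots,x_n)$.

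For a domain $D$, let $D^+$ be its integral closure in an algebraic closure of its fraction field. We use the same notation for integral schemes. We need the following known results in characteristic $p$. In (F1)–(F3), $(D,P)$ is an excellent normal local domain and $J^*$ denotes tight closure.

- **(F1)** [HH] Every system of parameters of $D$ is a regular sequence on $D^+$.
- **(F2)** [S] If $J$ is generated by part of a system of parameters, then $J^*=JD^+\cap D$.
- **(F3)** [A, Proposition 2.4] If $z\notin J^*$, there is $q_0$ with $(J^{[q]}:z^q)\subset P^{[q/q_0]}$ for all large $q$.
- **(F4)** Let $Y\to\operatorname{Spec}R$ be projective and surjective, with $Y$ integral, and let $\mathcal L$ be ample on $Y$. Let $s\in\mathbb Q$.
  - If $s\ge0$, then $H^j(Y^+,\mathcal L^s)=0$ for $j>0$. For $s=0$ this is [Bh, Theorem 1.5]. For $s>0$ it follows from Serre vanishing and Frobenius.
  - If $s<0$, then $H^j(\mathbf R\Gamma_{\mathfrak m}\mathbf R\Gamma(Y^+,\mathcal L^s))=0$ for $j<\dim Y$ [BMP+, Corollary 3.7].

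In (F4), rational exponents reduce to integral ones on a finite cover of $Y$.

### 6.1. Sufficiency, and first consequences of equality

Let $f\in I^m$ have initial exponent $\gamma\in\Gamma_m$, and let $t\gamma\le\mathbf 1$. Then $f^{\lfloor t(q-1)\rfloor}\notin\mathfrak m^{[q]}$. So every ideal satisfying (H) has
$$\operatorname{fpt}(I)\ge g_I(\mathbf 1)\ge E.$$
If $\operatorname{fpt}(I)\le E$, then Lemma 2.2(2) and (3.3) give
$$g_I=\langle\lambda,\cdot\rangle\ \text{ on }\mathbb R^l_{>0},\qquad e(I|_L)=(\lambda_1\cdots\lambda_l)^{-1}.\tag{6.1}$$

Suppose $S$ and $y$ are as in Theorem C. We may assume that $S$ is normal. Put $\mathfrak q=(y_1^{d_1},\dots,y_l^{d_l})$. Since $IS\subset\overline{\mathfrak q}$, there is $C$ with $I^{m+C}\subset\mathfrak q^m$ for all $m$. By the pigeonhole principle, $\mathfrak q^{\lceil qE\rceil}\subset(y_1^q,\dots,y_l^q)$. The regular ring $R$ is a direct summand of $S$, so
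$$I^{\lceil qE\rceil+C}\subset\mathfrak m^{[q]}S\cap R=\mathfrak m^{[q]}.$$
Hence $\operatorname{fpt}(I)=E$.

From now on assume $\operatorname{fpt}(I)=E$.

### 6.2. A length estimate

**Lemma 6.1.** *The monomials $x^\alpha$ with $\alpha\in[0,q)^n$ and $\langle\lambda,\alpha\rangle<m$ are linearly independent modulo $I^m+\mathfrak m^{[q]}$.*

*Proof.* Let $f\in I^m$ be congruent modulo $\mathfrak m^{[q]}$ to a nonzero polynomial $f_0$ with exponents in $[0,q)^n$. Put $\alpha=\operatorname{in}(f_0)$. We must show that $\langle\lambda,\alpha\rangle\ge m$.

Put $\beta=(q-\alpha_j)_{j\le l}$. Let $h\in I^r$ have initial exponent $\gamma\in\Gamma_r$, and let $t\gamma\le\beta$. For a power $Q$ of $p$, the initial exponent of $f_0^Qh^{\lfloor t(Q-1)\rfloor}$ lies in $[0,qQ)^n$. Hence $f^Qh^{\lfloor t(Q-1)\rfloor}\notin\mathfrak m^{[qQ]}$.

Letting $Q\to\infty$ gives $qE\ge m+tr$. Taking the supremum and using (6.1),
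$$qE\ge m+g_I(\beta)=m+qE-\langle\lambda,\alpha\rangle.\qquad\square$$

**Lemma 6.2.** *Fix $i\le l$. There are nonzero $h_q\in R$ with $\operatorname{ord}_{\mathfrak m}h_q=o(q)$ and*
$$h_q\,x_i^q\in I^{\lfloor\lambda_iq\rfloor}+(x_{>i})^{[q]}.$$

*Proof.* Let $\Sigma_m=\{\alpha\in\mathbb N^l:\langle\lambda,\alpha\rangle<m\}$. The preceding proof, with $q$ large, shows that $\Sigma_m\subset\mathbb N^l\setminus\Gamma_m$. Both sets have $e_lm^l/l!+O(m^{l-1})$ elements, so their difference has $O(m^{l-1})$ elements.

Put $m=\lfloor\lambda_iq\rfloor$ and $\mathfrak c=I^m+(x_{>i})^{[q]}$. Let $b$ be the number of monomials in Lemma 6.1. An exponent $\alpha\notin\operatorname{in}(\mathfrak c)$ satisfies $\alpha_j<q$ for $j>i$, and $(\alpha_1,\dots,\alpha_l)\notin\Gamma_m$.

If $(\alpha_1,\dots,\alpha_l)\in\Sigma_m$, then also $\alpha_j<q$ for $j\le i$, because $\lambda_j\ge\lambda_i$. So at most $b$ exponents are of this kind. The others number $O(q^{l-1})\,q^{n-l}$. Thus
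$$\operatorname{length}(R/\mathfrak c)\le b+O(q^{n-1}).$$
Lemma 6.1 gives $\operatorname{length}(R/(\mathfrak c,x_i^q))\ge b$. So $(\mathfrak c:x_i^q)$ has colength $O(q^{n-1})$. It therefore contains an element of order $O(q^{1-1/n})$. $\square$

### 6.3. The filtration on $R^+$

For a positive rational $s=a/b$, let $F^s$ be the ideal of those $h\in R^+$ for which $h^b$ is integral over $I^aR^+$. Put $F^s=R^+$ for $s\le0$. For $0\le i\le l$, consider the following statement.

> **(P$_i$)** For every $j>i$ there is $y_j\in F^{\lambda_j}\cap\big(x_j+(x_{>j})R^+\big)$, with $y_j=x_j$ for $j>l$.

The statement (P$_l$) is trivial. We will prove (P$_0$) by descending induction.

Assume (P$_i$). Choose $f_1,\dots,f_i\in I$ whose restrictions generate a reduction of $I|_{L_i}$. Then $e(f_1,\dots,f_i,x_{>i})=e_i$. Let $S\subset R^+$ be a finite normal extension of $R$ containing the $y_j$, their coefficients in (P$_i$), and the finitely many rational powers of the $y_j$ and $f_j$ used below. Then $(y_{>i})S=(x_{>i})S$. Put
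$$\mathfrak q=(f_1,\dots,f_i,\ y_{i+1}^{d_{i+1}},\dots,y_l^{d_l})\subset\overline{IS}.$$

**Lemma 6.3.** $\overline{\mathfrak q}=\overline{IS}$.

*Proof.* For an integer $N\ge d_l$, put $\mathfrak n_N=(x_{l+1}^N,\dots,x_n^N)$. The ideal $I+\mathfrak n_N$ satisfies (H) with $n$ in place of $l$ and weights $(\lambda_1,\dots,\lambda_l,1/N,\dots,1/N)$. By subadditivity, its F-pure threshold is at most $E+(n-l)/N$. So (6.1) gives $e(I+\mathfrak n_N)=e_lN^{n-l}$.

Raising one parameter to a power multiplies the multiplicity by that power. Hence
$$e(\mathfrak q+\mathfrak n_NS)=d_{i+1}\cdots d_l\,N^{n-l}\,[S:R]\,e_i=[S:R]\,e_lN^{n-l}=e\big((I+\mathfrak n_N)S\big).$$
By Rees's theorem, $I\subset\overline{\mathfrak q+\mathfrak n_NS}$ for all large $N$. Integral closure is tested by discrete valuations centered at the maximal ideal of $S$. Letting $N\to\infty$ gives $I\subset\overline{\mathfrak q}$. $\square$

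In particular, (P$_0$) implies Theorem C. For the inductive step we use the extended Rees algebra and the ideal
$$\mathcal B=\bigoplus_{s\in\mathbb Q}F^sT^s,\qquad\mathfrak M=(\mathfrak m,\ IT,\ T^{-1})\mathcal B .$$

**Lemma 6.4.** $H^j_{\mathfrak M}(\mathcal B)=0$ *for* $j\le n$.

*Proof.* Let $Y$ be the blowup of $I$. Put $\mathcal L=I\mathcal O_Y$ and $\mathfrak N=(\mathfrak m,IT)\mathcal B$. The Čech complex on generators of $IT$ gives, in degree $s$, an exact triangle
$$\mathbf R\Gamma_{(IT)}(\mathcal B)_s\to F^s\to\mathbf R\Gamma(Y^+,\mathcal L^s).$$

For $s\ge0$, the second map is an isomorphism, by (F4) and the valuative criterion for integral closure. So $H^j_{\mathfrak N}(\mathcal B)_s=0$ for all $j$. For $s<0$, apply $\mathbf R\Gamma_{\mathfrak m}$. By (F4), the map $H^j_{\mathfrak N}(\mathcal B)_s\to H^j_{\mathfrak m}(R^+)$ is injective for $j\le n$.

Thus, for $j\le n$, the $\mathcal B$-module $H^j_{\mathfrak N}(\mathcal B)$ embeds in $\bigoplus_sH^j_{\mathfrak m}(R^+)T^s$. It vanishes for $j<n$ by (F1). For $j=n$, the element $T^{-1}$ acts injectively on it. The lemma follows from the exact sequences
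$$0\to H^1_{(T^{-1})}H^{j-1}_{\mathfrak N}(\mathcal B)\to H^j_{\mathfrak M}(\mathcal B)\to H^0_{(T^{-1})}H^j_{\mathfrak N}(\mathcal B)\to0.\qquad\square$$

### 6.4. The inductive step

Assume (P$_i$) with $i\ge1$, and keep the notation above. To prove (P$_{i-1}$), it suffices to show
$$x_i\in F^{\lambda_i}+(y_{>i})R^+.\tag{6.2}$$

**On the charts of the blowup.** Fix $f\in\{f_1,\dots,f_i\}$, and let $D$ be the normalization of $S[I/f]$. By Lemma 6.3, $D$ is also the normalization of $S[\mathfrak q/f]$. Consider the ideal
$$J=\big(f^{\lambda_i},\ y_{i+1}/f^{\lambda_{i+1}},\dots,\ y_n/f^{\lambda_n}\big)\subset D.$$

Its radical contains $f_1,\dots,f_i$ and $y_{>i}$, and hence the maximal ideal of $S$. It also contains $y_j^{d_j}/f$ for $i<j\le l$. So $D/\sqrt J$ is finite over a $k$-algebra generated by the $i-1$ nontrivial ratios $f_j/f$. It follows that $\dim D/J\le i-1$.

Let $P\supset J$ be a maximal ideal. By the dimension formula, $\dim D_P=n$. So the $n-i+1$ generators of $J$ are part of a system of parameters of $D_P$.

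Since $ID=fD$ and $(x_{>i})\subset J$, Lemma 6.2 gives $fh_qx_i^q\in J^{[q]}$. Let $v$ be a divisorial valuation centered at $P$. Its restriction to $R$ is divisorial, so (4.2) gives $v\le C\operatorname{ord}_{\mathfrak m}$ on $R$ for some $C$. Thus $v(fh_q)=o(q)$. On the other hand, $v(P^{[q/q_0]})$ grows linearly in $q$. By (F3), $x_i\in(JD_P)^*$.

Apply (F2) and (F1) at every such $P$. We conclude that $x_i\in JD^+$, and that the Koszul complex of the generators of $J$ on $D^+$ has no higher homology.

**Gluing.** Let $K$ be the Koszul complex on $\mathcal B$ of the sequence
$$\theta=\big(T^{-\lambda_i},\ y_{i+1}T^{\lambda_{i+1}},\dots,\ y_nT^{\lambda_n}\big),$$
placed in cohomological degrees $-(n-i+1),\dots,0$. By Lemma 6.3, the ideal $(\theta,f_1T,\dots,f_iT)$ has the same radical as $\mathfrak M$.

For $f$ as above,
$$\mathcal B[(fT)^{-1}]=\bigoplus_{s\in\mathbb Q}D^+\,(fT)^s.$$
In this ring, the entries of $\theta$ are unit multiples of the generators of $J$. So the higher homology of $K$, and the class of $x_i$ in $\mathcal B/(\theta)$, vanish after inverting any $f_jT$. They are also killed by $\theta$. Hence they are $\mathfrak M$-power torsion.

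Because the higher homology is torsion,
$$H^0_{\mathfrak M}(\mathcal B/(\theta))=H^0(\mathbf R\Gamma_{\mathfrak M}K).$$
By Lemma 6.4, $\mathbf R\Gamma_{\mathfrak M}K$ has cohomology only in degrees at least $(n+1)-(n-i+1)=i\ge1$. So this group vanishes, and $x_i\in(\theta)\mathcal B$. Taking the part of degree zero gives (6.2). This proves Theorem C. $\square$

### 6.5. Complements

**The exponents need not be integers.** Let $I=(x^p+z^{p+1},\,xz^p)\subset k[[x,z]]$. Then $e_1=p$ and $e_2=p^2+p+1$, so $d_2=p+1+1/p$.

In $S=k[[x,z^{1/p}]]$, put $y=x+z^{1+1/p}$. Then $\mathfrak mS=(y,z)$ and $IS=(y^p,\ yz^p-z^{d_2})$. Since $1/p+p/d_2>1$, we have $IS\subset\overline{(y^p,z^{d_2})}$. By §6.1, $\operatorname{fpt}(I)=E$. As $d_2\notin\mathbb Z$, the ideal $\overline I$ is not diagonal in any coordinates of $R$.

**The homogeneous case.** The proof recovers the classifications of [B1, B3] over $k$. Suppose $I$ is homogeneous, and write $y_i=x_i+\sum_{j>i}a_{ij}x_j$ as in (P$_0$). Let $\ell_i$ be the linear form obtained by replacing each $a_{ij}$ by its residue in $k$.

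With $N=[S:R]$, the norm of $y_i$ lies in $F^{N\lambda_i}\cap R$ and has lowest-degree form $\ell_i^N$. The ideal $F^{N\lambda_i}\cap R$ is homogeneous, so $\ell_i\in F^{\lambda_i}$. Lemma 6.3, applied to the $\ell_i$, gives $v_{\ell,\lambda}(I)\ge1$. The end of the proof of Theorem A then shows that the $d_i$ are integers and $\overline I=\overline{(\ell_1^{d_1},\dots,\ell_l^{d_l})}$.

**Stability fails for the F-pure threshold.** Take $I=(x^qz-xz^q)$ and $l=1$. Then $E=1/(q+1)$, $\operatorname{fpt}(I)\le1/q$ and $c_{\rm mon}(I)=2/(q+1)$. So Theorem A(1) fails for every constant if $c$ is replaced by $\operatorname{fpt}$, even for homogeneous ideals.
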